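\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\D}{{\mathbb D}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\Mer}{\mathrm{Mer}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fam}{\mathrm{Fam}}
\newcommand{\Deg}{\mathrm{Deg}}
\newcommand{\RH}{\mathrm{RH}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\spe}{\mathrm{sp}}
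\newcommand{\Ext}{\mathrm{Ext}}
\begin{document}

\title[Stokes structures]{Stokes structures for \'etale sheaves on $p$-adic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The $p$-adic Riemann existence theorem is extended to irregular
singularities. \'Etale local systems with meromorphic ramification on a
curve over $\C_p$ are tensor equivalent to Stokes local systems on the
corresponding complex curve, without restriction on $p$, the rank or the
slopes. Under this equivalence \'etale cohomology is dual to homology with
rapid decay.
\end{abstract}
\subjclass{Primary 14G22 14F20 34M40}
\maketitle

\section{Introduction}

Here are three equations for an unknown $z$ in terms of $x$:
\begin{align*}
dz/dx&=z &&\text{over }\C,\\
z^p-z&=x &&\text{over }\overline{\F}_p,\\
\log z&=x &&\text{over }\C_p.
\end{align*}
Each defines an object of rank one on the affine line which is additive in
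$x$ and badly singular at infinity. The first is the model for irregular
connections and the second for wildly ramified sheaves. The resemblance
between these two theories goes back to Deligne \cite{DMR} and Katz
\cite{Ka}, and it was the motive given by Bloch and Esnault \cite{BE} for
constructing homology with rapid decay. The complex theory has the advantage
of being topological: by a theorem of Deligne and Malgrange \cite{DMR},
\cite{Ma}, a connection amounts to a Stokes local system.

The third equation lies between the other two. It defines an \'etale sheaf
of infinite monodromy on the analytic line, whose restriction to a suitable
disc lifts the Artin--Schreier sheaf. Ramero \cite{R1} used it to define
meromorphic ramification and a Fourier transform. The local theory was
developed further in \cite{R2} and \cite{Fu}. For \emph{finite} monodromy,
the $p$-adic Riemann existence theorem of Gabber and L\"utkebohmert
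\cite{Lu} gives a global description by complex topology. We prove that
Ramero's sheaves have such a description too, namely by Stokes local systems.

Put $C=\C_p$ and fix a field isomorphism $\iota:C\cong\C$. Let $\ell\ne p$
be a prime, and let $O$ be the ring of integers in the completed maximal
unramified extension of a finite extension of $\Q_\ell$. Our coefficient
ring $\Lambda$ is a nonzero Artinian quotient of $O$, for instance
$\overline{\F}_\ell$. It is a union of finite rings. Fix an embedding
$\mu_{p^\infty}(C)\subset O^\times$. Analytic spaces are taken in the sense
of \cite{Be}. A \emph{local system} is an \'etale locally constant sheaf of
free $\Lambda$-modules of finite rank. It is \emph{finite} if a finite
\'etale cover trivializes it, which is automatic on a compact space. It is
\emph{Kummer}, on an annulus or a punctured disc, if a root of the
coordinate trivializes it. We identify Kummer local systems with local
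systems on a circle.

The map $\log:\{|z-1|<1\}\to\A^{1,\an}$ is a $\mu_{p^\infty}$-torsor. Write
$L$ for the associated local system, $L(f)$ for its pullback by a function
$f$, and $K_N(g)$ for the local system defined by $g^{1/p^N}$. Then
$L(f+g)=L(f)\otimes L(g)$. The exponential series trivializes $L$ on the
open disc of radius $|p|^{1/(p-1)}$, and $L$ is nontrivial on the closed
disc of that radius. For bounded $f$ and large $N$ there is a canonical
isomorphism
\begin{equation}\label{approx}
L(f)\cong K_N(1+p^Nf).
\end{equation}

Let $X$ be a smooth projective connected curve over $C$, let $D$ be a
nonempty finite set of points, and put $U=X\setminus D$. Choose a local
parameter $t$ at each point of $D$, scaled so that the conditions $|t|\le1$
define disjoint discs. A local system $F$ on $U^\an$ is \emph{meromorphic}
if near each point of $D$, after a substitution $x^e=1/t$,
\begin{equation}\label{mero}
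F\cong\bigoplus_{q\in xC[x]}L(q)\otimes T_q,\qquad T_q\text{ Kummer}.
\end{equation}
This decomposition is unique. We write $\gr_qF=T_q$, and $\Mer(U)$ for the
tensor category of meromorphic local systems.

A \emph{Stokes local system} is a local system $\bL$ of $\Lambda$-modules on
$U(\C)$ with the following structure at each point of $D$. On the circle of
directions of $x$ one is given subsheaves $\bL_{\le q}$, $q\in x\C[x]$,
equivariant under $\mu_e$, which locally come from a grading by free
modules. Here $q\le q'$ in a direction if $e^{q-q'}$ is bounded near that
direction. The graded pieces $\gr_q\bL$ are local systems on the circle. We
write $\St(U_\C)$ for this tensor category; see \cite{Sa}.

\begin{thm}\label{main}
There is a $\Lambda$-linear tensor equivalence
$$\RH:\Mer(U)\xrightarrow{\ \sim\ }\St(U_\C),$$
with isomorphisms $\gr_{\iota q}\RH(F)\cong\gr_qF$ compatible with tensor
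products and with $\mu_e$. On finite local systems it is the usual Riemann
existence equivalence. It commutes with passage to a quotient of $\Lambda$.
\end{thm}

For $\Lambda=\overline{\F}_\ell$ this computes the Tannakian fundamental
group of Ramero's category. Passing to the limit over $\Lambda$ identifies
$\ell$-adic meromorphic local systems with Stokes local systems over $O$.
An embedding $O\subset\C$ turns the latter into algebraic connections. Every
connection on $U_\C$ is obtained in this way for suitable $O$, because its
Stokes data lie in a finitely generated ring.

Let $\widetilde X$ be the real oriented blow-up of $X(\C)$ along $D$. The
sheaf $\bL_{\le0}$ lives on $\widetilde X$, and its cohomology is dual to
the rapid decay homology \cite{BE} of $\bL^\vee$.

\begin{cor}\label{cohom}
For $\Lambda=\overline{\F}_\ell$ and $F\in\Mer(U)$, there are natural
isomorphisms
$H^i(U^\an,F)\cong H^i(\widetilde X,\RH(F)_{\le0})$, $i=0,1$.
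\end{cor}

\begin{cor}\label{charp}
Suppose $(X,D)$ has good reduction, and let $U_k$ be the reduction of $U$
over $k=\overline{\F}_p$. Consider the local systems on $U_k$ on which each
wild inertia group acts through a commutative quotient; this includes all
those of rank less than $p$. There is an exact fully faithful functor from
this category to $\St(U_\C)$ which preserves rank and slopes. For
$\Lambda=\overline{\F}_\ell$ it preserves irreducibility and the groups
$\Ext^1$.
\end{cor}

\begin{ex}
(i). For a regular function $f$ on $U$, the construction sends $L(f)$ to the
constant local system with exponent the polar part of $\iota f$. Take
$U=\G_m$ and $f=\frac z2(u-\frac1u)$ with $z\ne0$. Then $H^1(U^\an,L(f))$ is
dual to the two-dimensional space of cycles underlying the Bessel integrals
of \cite{BE}.

(ii). Take $U=\A^1$. The local systems of rank two which have the form
$(L(x^d)\otimes T_+)\oplus(L(-x^d)\otimes T_-)$ near infinity, with $T_\pm$
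of rank one, are classified by the solutions of
$$hS_{2d}\cdots S_2S_1=1$$
in $\mathrm{GL}_2(\Lambda)$, up to diagonal conjugation. Here $h$ is
diagonal and the $S_i$ are alternately upper and lower unipotent. For $d=1$
all of them split.
\end{ex}

The proof replaces the exponents $q$ by $yq$ and lets $y$ tend to $0$. In
the limit the sheaf breaks into monomial pieces, which the Fourier transform
makes algebraic. The difficulty is to show that this deformation can be
continued over the whole disc $|y|\le1$, a $p$-adic counterpart of the
Painlev\'e property. It follows from an a priori estimate, Lemma
\ref{estimate}. The source of the estimate is that an automorphism of
$\Lambda$ also multiplies the exponents by a constant.

Several ingredients are borrowed. Following a Hurwitz space to a cusp is the
method of Bouw and Wewers \cite{BW}. The spectral values of Section
\ref{spectral} refine the breaks of \cite{R2} and imitate the Higgs field of
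Faltings \cite{Fa}. Lemma \ref{poly}(a) is Dwork's transfer principle, and
Lemma \ref{phase} is a form of Ramero's stationary phase. The equivalence
depends on choices, among them $\iota$ and a path from $y=1$ to $y=0$. We do
not treat higher dimensions, nor noncommutative wild inertia in Corollary
\ref{charp}.

We use three standard facts freely. A finite local system on a punctured
disc is Kummer near the puncture, so that finite local systems on $U^\an$
are algebraic \cite{Lu}. A finite \'etale cover of the complement of a
normal crossings divisor extends to a Kummer \'etale cover (Abhyankar's
lemma, \cite[Proposition 4.2.1]{DLLZ}). A section of an \'etale cover over a
compact analytic domain or fibre extends to a neighbourhood \cite{Be}.

\section{Spectral values}\label{spectral}

Let $A=\{\rho_1\le|x|\le\rho_2\}$ be an annulus over a complete
algebraically closed extension of $C$, and let $V$ be a local system of rank
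$n$ on $A$. Put $\theta=x\,d/dx$. We write $f\ll g$ for $f\le cg$, where $c$
depends only on $p$, $n$ and, when they occur, the integer $m$ and the set
$\sA$ below.

A disc about $x_0$ of radius $\tau|x_0|$ is said to have \emph{relative
radius} $\tau$. Each point $\xi\in A$ has a relative radius
$\tau(\xi)\in[0,1]$. The function $\tau$ is upper semicontinuous, and equals
$1$ at the Gauss points $\xi_\rho$, $\rho_1\le\rho\le\rho_2$. After
extension of scalars there is a rational point over $\xi$. Discs about it of
relative radius less than $\tau(\xi)$ map to $\xi$; we call them
\emph{generic discs}.

Let $Y\to A$ be the finite Galois cover defined by $V$. A Sylow $p$-subgroup
of its group is monomial, so it has an abelian subgroup $\Gamma$ of index
dividing $n!$. On $Z=Y/\Gamma$ the sheaf $V$ is a sum of characters. Locally
on $Z$, therefore,
\begin{equation}\label{omega}
V=\bigoplus_{j=1}^nK_N(g_j),\qquad\text{and we put}\qquad
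\omega_j=\frac{\theta g_j}{p^Ng_j}.
\end{equation}
Suppose $\tau(\xi)>0$. There is a point $z\in Z$ over $\xi$ whose degree $d$
satisfies $|d|\gg1$. Up to a tame extension, $\sH(z)$ is obtained from
$\sH(\xi)$ by a bounded number of successive $p$-th roots. By Hensel's lemma
and the binomial series, the section of $Z$ through $z$ extends over a
generic disc of relative radius $\gg\tau(\xi)$. This disc maps to $z$, so
the $|\omega_j|$ are constant on it.

We call the numbers $\omega_j(z)$ the \emph{spectral values} of $V$ at
$\xi$. If $K_N(g)$ is trivial on a disc of relative radius $\tau$, then $g$
is a $p^N$-th power of a unit, whence $|\theta g/p^Ng|\le1/\tau$. So the
spectral values are determined by the restriction of $V$ to the generic
disc, up to order and up to errors $\ll1/\tau(\xi)$. Conversely, the formula
$g_j^{1/p^N}=\exp\int\omega_j\,dx/x$ shows that $K_N(g_j)$ is trivial on a
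generic disc of relative radius $\gg\min(\tau(\xi),1/|\omega_j|)$. The
spectral value of $L(f)$ is $\theta f$. Define
$$\|V\|_\rho=\max(c_0,|\omega_1|,\dots,|\omega_n|)\qquad\text{at }\xi_\rho,$$
where the constant $c_0\ge1$ exceeds the ambiguity.

The section over the generic disc spreads to a neighbourhood of $z$. Hence
the same functions $\omega_j$ compute the spectral values at all points near
$\xi$. This is equally true when $V$ depends on parameters. In particular,
$\|V\|_\rho$ is \emph{continuous} in $\rho$ and in the parameters.

Write $e_k(\omega)$ for the elementary symmetric functions of the spectral
values.

\begin{lem}\label{poly}
Suppose $\|V\|_{\rho_1},\|V\|_{\rho_2}\le H$.
\begin{enumerate}
\item[(a)] $V$ is constant on all discs in $A$ of some relative radius
$\gg1/H$.
\item[(b)] There are analytic functions $h_1,\dots,h_n$ on $A$ such that
$|h_k-e_k(\omega)|\ll H^{k-1}$ at every $\xi_\rho$.
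\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $\varphi$ run through generators of $\sO(Y)$ over $\sO(A)$. The
series $\sum_i\binom{\theta}{i}\varphi\cdot w^i$ gives $\varphi$ along the
local section over $x(1+w)$. It converges on a disc of radius $\gg1/H$ at
the Shilov points of $Y$, since these lie over the ends of $A$. By the
maximum principle it converges there at every point.

(b) We first define $h_k$ locally. On the open set $\tau<1/H$ take $h_k=0$.
At any other point $\xi$ the spectral values are $\ll H$, by (a). Near such
a point, take for $h_k$ the trace of $e_k(\omega)$ from a neighbourhood of
$z$, divided by $d$. All these local functions are $\ll H^k$, and two of
them differ by $\ll H^{k-1}/\tau$ at every point with $\tau>0$.

Since $A$ is a compact tree, we can refine the covering to a finite one
whose overlaps are disjoint open annuli, each separating $\P^1$ into two
sides. Let $f$ be the difference on one overlap, an annulus about $b$. The
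estimate reads $|f/x|\ll H^{k-1}/r$, where $r=\tau|x|$ is the radius of the
point. Split the Laurent series of $f/x$ in $x-b$ into its regular part
$f_+$ and its polar part $f_-$. Then $|f_+|\ll H^{k-1}/r$ on the whole inner
side, by the maximum principle. On the outer side,
$|f_-|\ll H^{k-1}/|x-b|\le H^{k-1}/r$. Correct the local functions by $xf_+$
on the inner side and by $xf_-$ on the outer side, with suitable signs.
After doing this for each overlap they glue, and at $\xi_\rho$ they have
changed by $\ll H^{k-1}$.
\end{proof}

Let $\sigma$ be an automorphism of $\Lambda$, acting on $\mu_{p^\infty}$ by
$\zeta\mapsto\zeta^\nu$ with $\nu\in\Z_p^\times$. Then
$\sigma L(f)=L(\nu f)$, and $\sigma$ multiplies spectral values by $\nu$.
Using powers of Frobenius, we can choose $\sigma$ to fix any given finite
subring, with $|\nu-1|$ any sufficiently small power of $p$.

\begin{lem}\label{three}
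Put $\varepsilon=|\nu-1|$, and assume that it is small and nonzero.
\begin{enumerate}
\item[(a)] If $\sigma V\cong V$, then $\|V\|_\rho\ll1/\varepsilon$ for all
$\rho$.
\item[(b)] Suppose $\|V\|\le H$ on $A$, and
$[\rho/b,\rho b]\subset[\rho_1,\rho_2]$ with $1\le b\le H$. Then either
$\|V\|_\rho\ll Hb^{-1/n}$ or $\|V\|_\rho\in p^\Z$.
\item[(c)] Suppose $\|V\|\le H$ on $A$, and $\sigma V\cong\lambda^*V$, where
$\lambda$ is the $m$-th root of $\nu$ near $1$, acting by
$x\mapsto\lambda x$. Then there are constants $\gamma_k$ such that
$$|e_k(\omega)-\gamma_kx^{km}|\ll H^{k-1}/\varepsilon
\qquad\text{at }\xi_\rho,\quad p\rho_1\le\rho\le\rho_2/p.$$
\end{enumerate}
\end{lem}
\begin{proof}
(a) The eigenvalues of an element of $\Gamma$ are permuted by
$\zeta\mapsto\zeta^\nu$, so their orders are $\ll1/\varepsilon$. Thus we may
take $p^N\ll1/\varepsilon$ in \eqref{omega}. Also $|\theta g_j/g_j|\ll1$ at
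$z$, because $g_j$ is a unit on the generic disc.

(b) At $\xi_\rho$ the function $h_k$ differs from its constant Laurent
coefficient by $\ll H^k/b$. By continuity of roots, each $\omega_j$ lies
within $\ll Hb^{-1/n}$ of a constant $c_j$. Taking the trace from $\sH(z)$
gives
$$|p^{-N}\theta g/g-dc_j|\ll Hb^{-1/n},$$
where $g\in\sH(\xi_\rho)$ is the norm of $g_j$. Expand just inside the
circle $|x|=\rho$. The constant term of $\theta g/g$ is an integer when $g$
is rational, so it lies in $\Z_p$ in general. Since $|d|\gg1$, it follows
that $\omega_j$ lies within $\ll Hb^{-1/n}$ of $\Q_p$.

(c) The hypothesis gives $|\nu^kh_k(x)-h_k(\lambda x)|\ll H^{k-1}$ on $A$.
Write $h_k=\sum_ih_{k,i}x^i$. At both ends of $A$ we get
$$|h_{k,i}x^i|\cdot|\lambda^{km}-\lambda^i|\ll H^{k-1}.$$
For $i\ne km$ the second factor is $\gg\varepsilon/(1+|i|_\infty)$. On the
smaller annulus we gain a factor $p^{-|i|_\infty}$. So we can take
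$\gamma_k=h_{k,km}$.
\end{proof}

The next two lemmas turn information at a Gauss point into a splitting of
the sheaf. The first is a form of Hartogs' theorem.

\begin{lem}\label{hartogs}
Let $S$ be a smooth connected affinoid curve. Let $A$ be a closed disc or a
circle, with Gauss point $\xi$, and let $Y\to S\times A$ be finite. If a
section over $S_{\sH(\xi)}$ extends over $S'\times A$ for some nonempty open
$S'\subset S$, then it extends over $S\times A$.
\end{lem}
\begin{proof}
By partial fractions, $\sO(A)$ has a closed complement in $\sH(\xi)$ with an
orthogonal basis. The section is a homomorphism
$\sO(Y)\to\sO(S)\widehat\otimes\sH(\xi)$. Its components along that basis
take values in $\sO(S)$ and vanish on $S'$, so they vanish.
\end{proof}

\begin{lem}\label{split}
Let $\sA\subset C$ be finite and $m\ge1$. For small $\kappa>0$ and large
$B$, the following holds. Let $V$ be a local system on the circle
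$|yx^m|=B$, where $y$ is a nonzero constant. Suppose each spectral value at
the Gauss point lies within $\kappa B$ of $myax^m$ for some $a\in\sA$. Then
there is a unique decomposition
$$V=\bigoplus_{a\in\sA}L(yax^m)\otimes V_a,\qquad\|V_a\|\le\kappa B.$$
\end{lem}
\begin{proof}
Fix a closed disc $\Delta$ about $0$, with coordinate $w$, on which the
$L(aw)$, $a\in\sA$, are pairwise nonisomorphic. Let $\widetilde\Delta$ be
the connected abelian cover that they define, with a base point over $0$.
The disc $\Delta$ acts on the circle $A$ by $yx^m\mapsto yx^m+w$. Its orbits
have relative radius $\ll1/B$. By hypothesis, on the generic orbit $V$ is a
sum of the $L(aw)$ tensored with constant sheaves. So it becomes constant on
$\widetilde\Delta$.

On $\widetilde\Delta\times A$, consider the finite cover of isomorphisms
between the pullbacks of $V$ by the projection and by the action. (Here we
descend $V$ to a finite subring of $\Lambda$.) The identity section at the
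base point extends to a neighbourhood of that point, and also over
$\widetilde\Delta_{\sH(\xi)}$. By Lemma \ref{hartogs} it extends everywhere.
Restricting it to the other points over $0$ gives an action of
$\mathrm{Gal}(\widetilde\Delta/\Delta)$ on $V$. The eigenspaces give the
decomposition. It is unique because it is unique on the generic orbit.
\end{proof}

\section{Deformation}

Fix $e$, and at each point of $D$ a finite $\mu_e$-stable set
$Q\subset xC[x]$ of polynomials of degree at most $M$, where $M\ge1$. Let
$Q_m$ be the set of truncations $q_{>m}$, $q\in Q$, obtained by deleting the
terms of degree at most $m$. Thus $Q_M=\{0\}$ and $Q_0=Q$. Let $\D^*$ be the
punctured disc $0<|y|\le1$, and let $B$ be a large power of $p$. Put
$$R_m=(B/|y|)^{1/m}\quad(1\le m\le M),\qquad R_{M+1}=1,\qquad R_0=\infty,$$
and let $A_m$ be the region $R_{m+1}\le|x|\le R_m$, with $x\neq\infty$.

A \emph{split system} of size $B$ and parameter $y$ consists of the
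following data, equivariant under $\mu_e$:
\begin{itemize}
\item a local system $F^M_0$ on the complement in $X$ of the discs
$|x|>R_M$;
\item at each point of $D$, finite local systems $F^m_c$ on $A_m$, for
$0\le m<M$ and $c\in Q_m$;
\item for $1\le m\le M$ and $c\in Q_m$, isomorphisms
\begin{equation}\label{glue}
F^m_c\cong\bigoplus_aL(yax^m)\otimes F^{m-1}_{c+ax^m}
\qquad\text{on }|x|=R_m.
\end{equation}
\end{itemize}
Using \eqref{glue} we extend each $F^m_c$ outwards, starting with $m=1$. In
the end $F_0^M$ becomes a meromorphic local system with exponents $yq$. This
functor is fully faithful, by the uniqueness in \eqref{mero}. Every
meromorphic local system with these exponents comes from a split system once
$B$ is large.

The definition also makes sense over a connected curve $S$ which is \'etale
over $\D^*$. We then require all the $F^m_c$ to be finite local systems on
the corresponding regions over $S$. We may always increase $B$, $Q$, $M$ and
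$e$. Fix a universal pro-finite \'etale cover $\widetilde S$ of $\D^*$. Let
$\Fam$ be the direct limit, over these enlargements and over the finite
levels $S$ of $\widetilde S$, of the categories of split systems over $S$.
It is a tensor category.

\begin{thm}\label{deform}
Restriction to any $C$-point of $\widetilde S$ is a tensor equivalence
$\Fam\to\Mer(U)$.
\end{thm}
\begin{proof}
There is a second way of gluing a split system. Take $N$ large in terms of
$B$ and $Q$. By \eqref{approx}, we may replace $L(yax^m)$ in \eqref{glue} by
$K_N(1+p^Nyax^m)$, and extend outwards with the latter sheaf. The result is
a \emph{finite} local system $G$ on the complement of $D$ and of the points
\begin{equation}\label{branch}
x^m=-1/(p^Nya),\qquad a\neq0,
\end{equation}
where $a$ runs through the coefficients of $x^m$ in $Q$. We call $G$ the
\emph{algebraic model}. For large $N$ the points \eqref{branch} are distinct
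for all $y\in\D^*$, since those with different $m$ have different absolute
values.

\begin{lem}\label{rigid}
For two split systems over $S$, the morphisms between their fibres form a
locally constant sheaf on $S$, trivialized by a finite \'etale cover.
\end{lem}
\begin{proof}[proof of lemma]
By Abhyankar's lemma, the cover trivializing the two algebraic models
extends to a smooth proper curve over $S$. Its Stein factorization shows
that the assertion holds for morphisms of algebraic models. A morphism of
split systems is a morphism of algebraic models which respects the
successive direct sum decompositions on the regions $|x|\ge R_m$. These
regions have connected fibres, so this is a locally constant condition on
$S$.
\end{proof}

This proves full faithfulness. It also shows that two split systems over $S$
which are isomorphic at one point are isomorphic at every geometric point.

Now let $F$ be a meromorphic local system with exponents $y_0q$, where
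$y_0\in\D^*(C)$. It remains to extend $F$. From here on, the constants in
$\ll$ may depend on $F$, $Q$ and $y_0$, but not on $B$. Let $n$ be the rank
of $F$.

\begin{lem}\label{estimate}
There is an $\eta>0$ such that the following holds for large $B$. Let a
split system of size $B$ be given over a connected $S$, with fibre $F$ at a
point $s_0$ over $y_0$. Then at every point of $S$,
$$\|F^{m-1}_c\|_{R_m}\ll B^{1-\eta}\qquad(1\le m\le M,\ c\in Q_{m-1}).$$
The implied constant does not depend on $S$.
\end{lem}
\begin{proof}[proof of lemma]
Choose $R$ such that $F=\bigoplus L(y_0q)\otimes T_q$ on $|x|\ge R$. The
restriction of $F$ to the complement of the discs $|x|>R$, the $T_q$, and
this isomorphism on $|x|=R$ are all defined over a finite subring of
$\Lambda$. We use only automorphisms $\sigma$ fixing this subring. Then
\begin{equation}\label{sigma}
\sigma F\text{ is obtained from }F\text{ by replacing }L(y_0q)\text{ with }
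L(\nu y_0q)\text{ on }|x|\ge R.
\end{equation}
Applying $\sigma$ to the whole split system gives one with parameter
$\nu y$. We shall construct it in two other ways.

\emph{Step 1: a first bound.} Take $|\nu-1|$ to be a small constant times
$1/B$. Then $L((\nu-1)yax^m)$ is canonically trivial on $|x|=R_m$. So the
same sheaves $F^m_c$ also form a split system with parameter $\nu y$. At
$s_0$ it is $\sigma F$, by \eqref{sigma}. By Lemma \ref{rigid},
$\sigma F^m_c\cong F^m_c$ at every geometric point of $S$. Lemma
\ref{three}(a) gives
\begin{equation}\label{first}
\|F^m_c\|\ll B\qquad\text{throughout }A_m.
\end{equation}

\emph{Step 2: the middle circles.} For $1\le m\le M$ put
$P_m=(R_mR_{m+1})^{1/2}$. Since $|y|\le1$, we have
$$R_m/P_m=P_m/R_{m+1}\ge B^\alpha,\qquad\alpha=\frac1{2M(M+1)}.$$
We may assume $P_M>R$. At $s_0$, the sheaf $F^m_c$ near $|x|=P_m$ is a sum
of terms $L(y_0(q-c))\otimes T_q$ with $\deg(q-c)\le m$. Hence
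$\|F^m_c\|_{P_m}\ll B^{1-\alpha}$ at $s_0$. By \eqref{first} and Lemma
\ref{three}(b), at any point of $S$ this quantity is either
$\ll B^{1-\alpha/n}$ or a power of $p$. It is continuous and $S$ is
connected. With $\beta=\alpha/2n$, we conclude that
\begin{equation}\label{middle}
\|F^m_c\|_{P_m}\ll B^{1-\beta}\qquad\text{everywhere on }S.
\end{equation}

\emph{Step 3: homogeneity.} Now take $\varepsilon=|\nu-1|$ to be a small
constant times $B^{\beta-1}$. Let $\lambda_m$ be the $m$-th root of $\nu$
near $1$. Cut the system along the circles $|x|=P_m$, and put $P_0=\infty$.
Pull back the piece $P_m\le|x|\le P_{m-1}$ by $x\mapsto\lambda_mx$, and
leave the innermost piece as it is. This turns $L(yax^m)$ in \eqref{glue}
into $L(\nu yax^m)$. By \eqref{middle} and Lemma \ref{poly}(a), on the circle
$|x|=P_m$ each of these pullbacks of $F^m_c$ is canonically isomorphic to
$F^m_c$. So the pieces glue again, to a split system over $S$ with parameter
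$\nu y$.

Its fibre at $s_0$ is again $\sigma F$. Indeed, write $q_{\le m}=q-q_{>m}$.
On the $m$-th piece,
$$|y_0q_{\le m}(\lambda_mx)-\nu y_0q_{\le m}(x)|
\ll\varepsilon B^{1-\alpha},$$
because the terms of degree $m$ cancel. The same bound holds for
$(\nu-1)y_0q$ on $R\le|x|\le P_M$. The bound tends to $0$ with $1/B$, so $L$
of each of these differences is canonically trivial. The trivializations
agree with the gluing, since all of them are given by the exponential
series. Now \eqref{sigma} applies.

By Lemma \ref{rigid}, at every geometric point of $S$ we have
\begin{equation}\label{homog}
\sigma F^m_c\cong\lambda_m^*F^m_c\qquad\text{on }P_m\le|x|\le P_{m-1}.
\end{equation}
Here $F^m_c$ is extended across $R_m$ by \eqref{glue}.

\emph{Step 4: conclusion.} Put $\delta=\beta/(nM+1)$. Apply Lemma
\ref{three}(c) to \eqref{homog} on the annulus
$R_m/p\le|x|\le pB^\delta R_m$. By \eqref{first} and \eqref{glue}, we can
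take $H\ll B^{1+m\delta}$. For $R_m\le\rho\le B^\delta R_m$, the spectral
values of $F^m_c$ then satisfy
\begin{equation}\label{gamma}
|e_k(\omega)-\gamma_kx^{km}|\ll B^{k-\beta+nM\delta}
\le B^{-\delta}(|y|\rho^m)^k.
\end{equation}
These spectral values are the sums of $myax^m$ and a spectral value of
$F^{m-1}_{c+ax^m}$. At $\rho=B^\delta R_m$ the second summand is
$\ll B\le B^{-\delta}|y|\rho^m$, by \eqref{first}. Hence $\gamma_k$ differs
by $\ll B^{-\delta}|y|^k$ from the $k$-th symmetric function of the numbers
$mya$, counted with their multiplicities.

Insert this in \eqref{gamma}. For every $\rho$ in the interval, each
spectral value of $F^m_c$ lies within $\ll B^{-\delta/n}|y|\rho^m$ of some
$mya'x^m$. Consequently the ratio
$$\|F^{m-1}_{c+ax^m}\|_\rho\big/|y|\rho^m$$
is either $\ll B^{-\delta/n}$ or $\gg1$. It is continuous in $\rho$, and the
first alternative holds at the outer end. So it holds at $\rho=R_m$. This
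proves the lemma with $\eta=\delta/n$.
\end{proof}

We return to the theorem. Fix a large $B$, and let $G$ be the algebraic
model of $F$. By the Riemann existence theorem, $G$ is algebraic. Fix a base
point on $X$ outside the discs $|t|\le 1$. The fundamental group of the
configuration space of the branch points acts on the finite set of
homomorphisms from the fundamental group of the punctured curve to the
monodromy group of $G$. Therefore $G$ extends to the universal punctured
curve over a finite \'etale cover of the configuration space. Pull back
along the map from $\D^*$ given by \eqref{branch}. We obtain a connected
finite \'etale cover $S\to\D^*$, a point $s_0$ over $y_0$, and a family $G$
over $S$ with the given fibre at $s_0$. We may assume that $y$ has an
$M!$-th root on $S$. Then the regions $|x|=R_m$ and $|x|\ge R_m$ are
products, in the coordinate $y^{1/m}x$.

Take $\kappa$ as in Lemma \ref{split}. Consider the points of $S$ near which
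$G$ is the algebraic model of a split system satisfying
\begin{equation}\label{open}
\|F^{m-1}_c\|_{R_m}<\kappa B\qquad\text{for all }m,c.
\end{equation}
They form an open set. It contains $s_0$: for $y$ close to $y_0$ the sheaves
$F^m_c$ of $F$ form a split system with parameter $y$, as in Step 1, and its
algebraic model agrees with $G$ near $s_0$ by the proof of Lemma
\ref{rigid}. Let $W$ be the connected component of $s_0$ in this open set.
By the uniqueness in Lemma \ref{split}, the local split systems glue over
$W$. Lemma \ref{estimate} then improves \eqref{open} to $\ll B^{1-\eta}$ on
all of $W$.

Let $s$ be a point in the closure of $W$. By continuity, the spectral values
of $G$ at $s$ and radius $R_M$ lie within $\ll B^{1-\eta}$ of the numbers
$Myax^M$. By Lemma \ref{split}, $G$ splits on that circle in the geometric
fibre. The splitting is unique, so it descends to $\sH(s)$. It spreads to
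the circle over a connected affinoid neighbourhood $S'$ of $s$, on which we
may assume \eqref{open} for $m=M$. Over $W\cap S'$ it is the given
splitting, and so extends over $|x|\ge R_M$.

Apply Lemma \ref{hartogs} to the projectors. They are sections of the finite
cover of endomorphisms of $G$, normalized across the branch points. We find
that the splitting extends over $|x|\ge R_M$ on all of $S'$. Twist the
summand of index $a$ by $K_N(1+p^Nyax^M)^{-1}$. The result is unramified
along the branch points of level $M$, because this is so over $W\cap S'$.
Repeat the argument for these sheaves at level $M-1$, and so on down to
level $1$. This shows $s\in W$. Hence $W=S$, and $F$ extends to a split
system over $S$.
\end{proof}

Next we describe $\Fam$ at $y=0$. Let $\Mer_m$ be the category of local
systems on $\G_m^\an$, with coordinate $u$, which are Kummer near $0$ and of
the form $\bigoplus_aL(au^m)\otimes T_a$ near $\infty$, with $T_a$ Kummer.
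Write $\Psi E$ for the germ of $E\in\Mer_m$ at $0$, and $\gr_aE=T_a$. A
\emph{degenerate system} is a finite local system $E$ on $U$ together with
the following $\mu_e$-equivariant data at each point of $D$: objects
$E^m_c\in\Mer_m$, for $1\le m\le M$ and $c\in Q_m$, and isomorphisms
\begin{equation}\label{nodes}
(\text{germ of }E)\cong\Psi E^M_0,\qquad
\gr_aE^m_c\cong\Psi E^{m-1}_{c+ax^m}\quad(m>1).
\end{equation}
These form a tensor category $\Deg$.

Each finite level of $\widetilde S$ extends to a branched cover of the
closed disc. Choose compatible points over $y=0$, which we call the
\emph{cusp}, and compatible roots of $y$ on $\widetilde S$.

\begin{thm}\label{cusp}
Passage to the cusp is a tensor equivalence $\Fam\to\Deg$.
\end{thm}
\begin{proof}
Put $u_m=y^{1/m}x$, and $u_{M+1}=x$. Near the cusp, the family of annuli
$A_m$, $m\geq 1$, degenerates to two discs meeting in a node. Their
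coordinates are $1/u_{m+1}$ and $u_m$. By Abhyankar's lemma, $F^m_c$ extends
as a local system over this degeneration once we extract suitable roots of
$y$ and $x$. So it has a limit on each of the two punctured discs, and the
Kummer germs of these limits at the node are identified. The sheaves $F^0_q$
have limits in the coordinate $u_1$ in the same way.

In the limit, \eqref{glue} becomes a gluing with the sheaves $L(au_m^m)$. It
produces the objects $E^m_c$. The limit of $F^M_0$ in the fixed curve $X$ is
$E$, and the nodes give \eqref{nodes}. This defines a tensor functor, which
is unaffected by enlarging $B$.

A morphism of the limits extends uniquely to the nearby fibres, because it
is a section of a finite \'etale cover over a compact fibre. By Theorem
\ref{deform} it then extends over $\widetilde S$. So the functor is fully
faithful.

Conversely, let a degenerate system be given. Choose $B$ such that each
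$E^m_c$ is split for $|u|^m\ge B$, and place $E^m_c$ in the coordinate
$u_m$. For small $y$, the two sheaves meeting on $A_m$ are both Kummer near
$|x|=P_m$. We glue them by \eqref{nodes}, using the roots of $y$. This gives
a split system over a Kummer cover of a small punctured disc, with the
prescribed limit. Choose a $C$-point of $\widetilde S$ in the corresponding
neighbourhood of the cusp. By Theorem \ref{deform} the fibre at that point
extends to an object of $\Fam$. By Lemma \ref{rigid} this object agrees near
the cusp with the system just constructed.
\end{proof}

The germs of $F^0_q$ at $x=\infty$ form a locally constant family of Kummer
local systems over $S$, again by Abhyankar's lemma. This family is constant
on $\widetilde S$. Restrict to a point over $y=1$ and to the cusp. We obtain
a tensor equivalence
\begin{equation}\label{merdeg}
\Mer(U)\simeq\Deg,\qquad\text{under which}\quad
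\gr_{c+ax}F\cong\gr_aE^1_c.
\end{equation}

\section{Fourier transform}

Let $\St_m$ be the category of local systems on a circle with a Stokes
filtration whose exponents have the form $au^m$. Write $\Psi$ for the
underlying local system.

\begin{thm}\label{monomial}
There are tensor equivalences $\Mer_m\simeq\St_m$. They commute, as tensor
functors, with $\Psi$, with $\bigoplus_a\gr_a$, with rotation by roots of
unity, and with the substitutions $u\mapsto u^d$.
\end{thm}
\begin{proof}
We begin with $m=1$, and call the coordinate $v$. For a complex $K$ on the
analytic line with coordinate $\xi$, let $\widehat K$ be its Fourier
transform \cite{R1}, with stalks
$$\widehat K_v=R\Gamma_c(\A^{1,\an},K\otimes L(\xi v)).$$
We use the following vanishing principle.
\begin{enumerate}
\item[(V)] Let $\Omega$ be stable under translation by a closed disc
$\Delta$ about $0$, and let $K$ be equivariant for this action. If $L(cw)$
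is nontrivial on $\Delta$, then $R\Gamma_c(\Omega,K\otimes L(c\xi))=0$.
\end{enumerate}
Indeed, by translation and base change, the constant complex on $\Delta$
with this value is isomorphic to its twist by $L(cw)$. In particular
$R\Gamma_c(\A^{1,\an},L)=0$. As usual, it follows that the Fourier transform
is invertible. By the K\"unneth formula it turns $!$-convolution into tensor
product.

Call a sheaf \emph{monodromic} if it is constructible and Kummer on $\G_m$.
In the next lemma we allow stalks of finite length which are not free.

\begin{lem}\label{phase}
Let $K$ be a sheaf which is lisse outside a finite set $\Sigma$ of
$C$-points and Kummer near each of them. Suppose that
$K=\bigoplus_{a\in\Sigma'}L(-a\xi)\otimes T_a$ near $\infty$, where
$\Sigma'$ is finite, $0\in\Sigma'$, and the $T_a$ are Kummer. Then the
cohomology sheaves of $\widehat K$ are lisse of finite length outside
$\Sigma'$ and Kummer near each point of $\Sigma'$. Near $\infty$,
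$$\widehat K=\bigoplus_{b\in\Sigma}L(bv)\otimes\widehat{K_b},$$
where $K_b$ is the monodromic sheaf with the germ of $K$ at $b$.
\end{lem}
\begin{proof}[proof of lemma]
Suppose first that $K$ is monodromic. By (V), a stalk $\widehat K_v$,
$v\neq0$, is the cohomology of a large closed disc. It has finite length by
\cite{Be2}. Moreover $K$ is equivariant for $\xi\mapsto\lambda^d\xi$, for
some $d$, so $\widehat K$ is equivariant too. Thus $\widehat K$ is Kummer on
$\G_m$. We now treat a general $K$.

\emph{Near $\infty$.} Outside small discs about the points of $\Sigma$, the
sheaf $K$ is constant on all discs of some fixed radius. By (V), for large
$|v|$ only the small discs contribute to $\widehat K_v$. The same is true of
the $K_b$, and the formula follows.

\emph{Near $a\in\Sigma'$.} Separate the cohomology into the contributions of
$|\xi|\le R$ and of $|\xi|>R$, with $R$ large. When $|v-a|R$ is small, the
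first is independent of $v$. In the second, only the summand of index $a$
survives, by (V). So near $a$, the complex $\widehat K$ agrees with a
translate of $\widehat{j_!T_a}$ up to constant complexes. Here
$j:\G_m\to\A^1$ is the inclusion. An extension of Kummer sheaves is Kummer
near the puncture, so the assertion follows.

\emph{Elsewhere.} Let $v$ vary in a small neighbourhood of a point outside
$\Sigma'$. By (V), $\widehat K$ is the contribution of a large disc
$|\xi|<R$. Using \eqref{approx}, replace $L(\xi v)$ by $K_N(1+p^N\xi v)$.
Outside the disc, replace also $L(-a\xi)$ by $K_N(1+p^Na\xi)^{-1}$. The
integrand is now algebraic, with disjoint singular points, so its
cohomology with compact support on the whole line is lisse in $v$. The
contribution of $|\xi|\ge R$ depends only on the $T_a$. It is lisse, as one
sees by applying the same construction to
$\bigoplus L(-a\xi)\otimes j_!T_a$, for which the contribution of the disc
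is lisse by the monodromic case. Hence $\widehat K$ is lisse.
\end{proof}

Let $\sP$ be the category of algebraic perverse sheaves $K$ on $\A^1_C$ with
$R\Gamma_c(\A^1,K)=0$. Over a ring, we mean constructible complexes of
finite Tor-dimension whose reduction to the residue field is perverse.

Let $K\in\sP$. Then $\widehat K_0=0$. For $v\ne0$ the complex $\widehat K_v$
is concentrated in degree $0$, because the lowest cohomology sheaf of $K$,
twisted by $L(\xi v)$, has neither $H^0_c$ nor $H^2_c$. By Lemma
\ref{phase}, $\widehat K=j_!F$ with $F\in\Mer_1$.

Conversely, let $F\in\Mer_1$, and let $K$ be the inverse transform of
$j_!F$. By Lemma \ref{phase}, its cohomology sheaves are lisse outside a
finite set, and Kummer near these points \emph{and near $\infty$}. So they
have finite monodromy, and $K$ is algebraic by the $p$-adic Riemann
existence theorem. We check perversity over the residue field. The complex
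$K$ lies in degrees $-1$ and $0$, and $\sH^0K$ has finite support. A section
of $\sH^{-1}K$ supported at a point $b$ would give, by Fourier transform, a
nonzero map $L(bv)[1]\to j_!F$, which is impossible. Finally
$R\Gamma_c(\A^1,K)=(j_!F)_0=0$. We have obtained a tensor equivalence
$\sP\simeq\Mer_1$.

To identify $\Psi$ and $\gr$, let $\spe_bK$ and $\spe_\infty K$ be the
nearby cycles at $\lambda=0$ of the families $K(b+\lambda\xi)$ and
$K(\xi/\lambda)$. They are monodromic. We form nearby cycles $\psi$ with the
covers $\lambda^{1/d}$, which makes sense for analytic sheaves as well. The
transforms of the two families are $L(-bv/\lambda)\otimes F(v/\lambda)$ and
$F(\lambda v)$. By (V), $\psi$ kills $L(cv/\lambda)\otimes T$ for $c\ne0$
and $T$ Kummer. So the base change morphism $Rf_!\psi\to\psi Rf_!$ gives
maps on $\G_m$,
\begin{equation}\label{local}
\widehat{\spe_bK}\to\gr_bF,\qquad\widehat{\spe_\infty K}\to\Psi F.
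\end{equation}
They are isomorphisms. Indeed, by (V) the integrals reduce to a fixed
compact disc in the rescaled variable, apart from terms killed by $\psi$,
and on that disc proper base change applies. For $f$ the addition map, the
same base change morphism gives the Thom--Sebastiani maps
$$\spe_bK*\spe_{b'}K'\to\spe_{b+b'}(K*K'),\qquad
\spe_\infty K*\spe_\infty K'\to\spe_\infty(K*K').$$
By transitivity of base change, \eqref{local} is compatible with these maps
and with tensor products.

The category $\sP$, the functors $\spe$ and the Thom--Sebastiani maps are
algebraic, so $\iota$ carries them to $\C$. There the following statement is
classical; see \cite[Chapter XII]{Ma}, \cite[\S2.3]{KKP},
\cite[Chapter 7]{Sa} and \cite[Chapter 2]{FJ}. \emph{The topological Laplace
transform is a tensor equivalence $\sP\simeq\St_1$. Under it, $\Psi$ and
$\bigoplus\gr_b$ are, as tensor functors, the Fourier--Sato transforms of
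$\spe_\infty$ and $\bigoplus\spe_b$.} The references use the Verdier dual
category and field coefficients. The filtration is given by sections over
half-planes, and the proofs apply unchanged to free $\Lambda$-modules.

On monodromic objects we now have two tensor equivalences with local systems
on the circle, one $p$-adic and one complex. Both commute with scaling, and
hence with the monodromy operator. They therefore differ by a tensor
autoequivalence of the representations of $\widehat\Z$ which preserves the
action of the generator. Such an autoequivalence is a twist by a
$\widehat\Z$-torsor over the coefficient ring. The torsor is trivial, since
$O$ is strictly henselian. Fix one trivialization over $O$, and use it for
$\Psi$ and for all the $\gr_b$. This proves the theorem for $m=1$. The
equivalence commutes with scaling of $v$, and is the identity on Kummer
local systems.

For general $m$, let $\pi$ be the map $v=u^m$. Direct image identifies
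$\Mer_m$ with the category of modules in $\Mer_1$ over the Kummer algebra
$\pi_*\Lambda$, and the tensor product with the tensor product over this
algebra. The same is true of $\St_m$ and $\St_1$. The theorem follows from
the case $m=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The order of two exponents in a given direction is decided by the leading
term of their difference. So a Stokes filtration is the same as a filtration
of level $M$, together with a filtration of level $M-1$ on each of its
graded pieces, and so on. This is the usual d\'evissage by level
(\cite[Chapter 3]{Sa}, or fission in \cite{Bo}). It says that $\St(U_\C)$
has the description that defines $\Deg$, with $U(\C)$ in place of $U$ and
$\St_m$ in place of $\Mer_m$. The Riemann existence theorem and Theorem
\ref{monomial} therefore give a tensor equivalence $\Deg\simeq\St(U_\C)$.
Composing with \eqref{merdeg}, we obtain $\RH$ and the assertion about
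$\gr$. A finite local system deforms trivially, so it is sent to its usual
complex counterpart. All the choices made are independent of $\Lambda$.
\end{proof}

\section{Cohomology and reduction}

\begin{proof}[Proof of Corollary \ref{cohom}]
The groups in degree $0$ are the morphisms from the unit object. An
extension of Stokes local systems splits locally, so
$\Ext^1(\Lambda,\bL)=H^1(\widetilde X,\bL_{\le0})$ in $\St(U_\C)$. The group
$H^1(U^\an,F)$ classifies extensions of $\Lambda$ by $F$ as local systems.
It suffices to show that these are meromorphic.

For $q\ne0$, apply (V) to the action of a fixed disc by translation of the
function $q(x)$. It shows that $L(q)\otimes T_q$ has no cohomology on any
closed annulus close enough to the puncture. Hence it has none on a small
punctured disc. So near a point of $D$ the extension class comes from
$H^1(T_0)$, and an extension of $\Lambda$ by $T_0$ is Kummer near the
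puncture.
\end{proof}

\begin{proof}[Proof of Corollary \ref{charp}]
We lift to $\Mer(U)$ by patching. Choose the local parameters on the smooth
model, so that the residue discs of $D$ are given by $|x|>1$. Let $F$ be a
local system on $U_k$ of the kind considered. After a tame substitution
$x^e=1/t$, its local monodromy is $\bigoplus_\chi\chi\otimes T_\chi$, with
$\chi$ running through characters of $p$-power order and $T_\chi$ tame.

Let $\zeta$ be a primitive $p^j$-th root of unity, and put
$$f_j(w)=\sum_{i<j}(\zeta^{p^i}-1)w^{p^i}/p^i.$$
On the closed unit disc, $L(f_j)$ has good reduction. The reduction is an
Artin--Schreier--Witt character $\chi_j(w)$ of order $p^j$ and Swan
conductor $p^{j-1}$ \cite{Mat}, \cite{Ke}. Every positive integer is
uniquely of the form $dp^{j-1}$ with $p\nmid d$. By induction on the Swan
conductor, each $\chi$ is uniquely a finite product
$\prod_{d,j}\chi_j(a_{d,j}x^d)$ with $a_{d,j}\in k$. Using Teichm\"uller
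lifts, put
$$q_\chi=\sum_{d,j}f_j([a_{d,j}]x^d).$$
This is compatible with $\mu_e$. Moreover, the Swan conductor of
$\chi/\chi'$ and the degree of $q_\chi-q_{\chi'}$ are both equal to the
largest $dp^{j-1}$ for which $a_{d,j}\ne a'_{d,j}$.

The sheaf $F$ lifts uniquely to the affinoid tube of $U_k$, and extends
slightly beyond it. The bounded Robba ring is henselian with residue field
$k((t))$. So on a thin annulus at the boundary of each residue disc, the
lift is canonically $\bigoplus L(q_\chi)\otimes T_\chi$. Gluing in these
sheaves gives $\widetilde F\in\Mer(U)$. The functor $F\mapsto\widetilde F$
is exact. Restriction to the tube shows that it is fully faithful and
preserves irreducibility. We compose it with $\RH$.

Rank and slopes are preserved, by the computation of degrees above. Suppose
$\Lambda=\overline{\F}_\ell$. An exact fully faithful functor is injective
on $\Ext^1$. On the two sides, $\dim\mathrm{Hom}-\dim\Ext^1$ is given by the
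Grothendieck--Ogg--Shafarevich formula and by Deligne's index formula
\cite{DMR}. These agree, since the Swan conductors of the sheaf of
homomorphisms equal its irregularities. So the map on $\Ext^1$ is bijective.
\end{proof}

\end{document}
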